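# Magnetic Properties of a Weakly Interacting Bose Gas with Spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** An ideal Bose gas with spin is a ferromagnet below its condensation temperature $T_0$, with magnetization $1-(T/T_0)^{3/2}$. We prove that the ferromagnetism survives a weak spin-independent repulsion, in the continuum and in the thermodynamic limit, for every spin and every $T<T_0$. The spontaneous magnetization tends to the ideal value when the coupling is removed after the field. For $T>T_0$ it vanishes at weak coupling.

---

An optical trap holds all the spin states of an atom at once [1], so that a Bose gas can be studied as a magnet. Simkin and Cohen [2] worked out the thermodynamics of the ideal spin-1 gas in a field. They found that Bose statistics alone makes it ferromagnetic below $T_0$ (see also [3]), with magnetization $1-(T/T_0)^{3/2}$. Real atoms collide, however. Ferromagnetism is a cusp of the free energy at zero field, and an arbitrarily small interaction might round it off.

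For spin-independent forces, some ground state is fully polarized, and at positive temperature the magnetization exceeds that of a paramagnet [4,5]. This bound vanishes with the field. Recently condensation was proved for spinless dilute hard spheres at some positive temperature [6], and spontaneous magnetization was proved for the lattice Heisenberg ferromagnet at low temperature [7]. The latter method also gives infinite cycles in the interchange process [8]. We know of no earlier proof of ferromagnetism at positive temperature in an interacting continuum Bose gas. Our aim is to prove it, at every temperature below $T_0$.

We use units with $\hbar^2/2m_{at}=k_BT=1$. Bosons of spin $f$, with $q=2f+1\ge2$ spin states, move on a three-dimensional torus $\Lambda$ with Hamiltonian
$$
H=-\sum_i\Delta_i+\lambda\sum_{i<j}v(x_i-x_j)-h\sum_i\sigma_i,\qquad \sigma_i\in\{-f,\dots,f\}. \tag{1}
$$
The potential $v\not\equiv0$ is continuous, nonnegative and of finite range, and has a nonnegative Fourier transform. With $p_s$ the kernel of $e^{s\Delta}$ on $\mathbb R^3$, the critical density of the ideal gas and the reduced temperature at density $\rho$ are given by
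$$
\gamma(x)=\sum_{k\ge1}p_k(x),\qquad \rho_c=q\gamma(0),\qquad t=T/T_0=(\rho_c/\rho)^{2/3}. \tag{2}
$$
Let $\Pi_\lambda(\mu,h)$ be the pressure in the thermodynamic limit. Let $\mu_\lambda$ be a chemical potential giving density $\rho$ at $h=0$, in the sense that $\rho$ lies between the one-sided $\mu$-derivatives of $\Pi_\lambda$. The spontaneous magnetization, relative to saturation, is
$$
m_\lambda=\frac1{f\rho}\,\partial_h^+\Pi_\lambda(\mu_\lambda,0). \tag{3}
$$

**Theorem.** *If $t>1$, then $m_\lambda=0$ for all sufficiently small $\lambda>0$. If $t<1$, then*
$$
\lim_{\lambda\downarrow0}m_\lambda=1-t^{3/2}. \tag{4}
$$
*In particular, for every $T<T_0$ the gas is ferromagnetic at all sufficiently small $\lambda>0$.*

We work in the loop representation at $h=0$ [9]. A configuration is a collection of Brownian loops of integer duration $k$, each with a *colour* $\sigma$. Loops of each colour are taken with Poisson weights for the measure
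$$
\mathfrak m=\sum_k \frac{e^{\mu k}}k\int dx\,W^k_{xx},
$$
where $W^k_{xy}$ is the unnormalized bridge measure. The weight is multiplied by $e^{-\lambda V}$, where $V$ is the pair energy integrated over one period. The particle number is $N=\sum k$ and the magnetic moment is $M=\sum\sigma k$. Adding a loop can only increase $V$, so for $g\ge0$
$$
\mathbb E\prod_{\rm loops}(1+g)\le\exp\Big(q\int g\,d\mathfrak m\Big). \tag{5}
$$

A set of paths defines occupation measures $X=(X_\tau)_{0\le\tau<1}$. Put $\langle X,X'\rangle=\int d\tau\iint v\,dX_\tau dX'_\tau$ and $v_0=\int v$. If $X$ has mass $N$ and lives in a cube $Q$, the Schwarz inequality gives
$$
v_0N^2\le|Q^+|\,\|X\|^2,\qquad\text{with } \|X\|^2=2V+v(0)N\text{ for paths}. \tag{6}
$$
Here $Q^+$ is $Q$ enlarged by the range of $v$. For a Brownian bridge of duration $s\ge1$, summing Gaussian densities gives
$$
\|\mathbb EX\|^2\le C\sqrt s,\qquad \mathbb E(\text{self-energy})\le Cs. \tag{7}
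$$
Throughout, the volume goes to infinity first, and $c,C$ denote positive constants independent of $\lambda$ and $\Lambda$.

The case $t>1$ is immediate. For $\mu<0$, Jensen's inequality and $v\ge0$ give $\Pi_\lambda\to\Pi_0$, so $\mu_\lambda<0$ at weak coupling. Then (5), with $1+g=q^{-1}\sum_\sigma e^{h\sigma k}$, shows that the field changes the pressure by $O(h^2)$.

From now on $\rho_s=\rho-\rho_c>0$. We need three statements, which are proved in the Appendix. The first is the Hartree–Fock equation of state (compare [10] for spinless dilute gases).

**(I)** *Let $v_1=\int v\gamma$, $\nu_c=v_0\rho_c+v_1$ and $e_c=\frac12v_0\rho_c^2+\frac q2\int v\gamma^2$. For $\nu>0$,*
$$
\lim_{\lambda\downarrow0}\frac{\Pi_\lambda(\lambda\nu,0)-\Pi_0(0,0)}\lambda=\nu\rho_c-e_c+\frac{(\nu-\nu_c)_+^2}{2v_0}. \tag{8}
$$

By convexity, $\mu_\lambda/\lambda\to\nu_c+v_0\rho_s$, and both one-sided densities at $\mu_\lambda$ tend to $\rho$.

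The upper bound in (4) follows. Directional derivatives of a convex function are subadditive, so for $h>0$
$$
f\rho\,m_\lambda\le f\partial_\mu^+\Pi_\lambda+\frac{\Pi_\lambda(\mu_\lambda-fh,h)-\Pi_\lambda(\mu_\lambda,0)}h .
$$
By (6), $\lambda V-\mu_\lambda N\ge\lambda N-C\lambda|\Lambda|$, and hence $\Pi_\lambda(\mu_\lambda-fh,h)\le\Pi_0(-fh,h)+C\lambda$. Letting $\lambda\to0$ and then $h\to0$ bounds the right side by $f\rho-f\rho_c$.

For the lower bound we look at the gas on the scale of the healing length. Fix $D\ge1$ with $12\pi^2/D^2\le v_0\rho_s/4$, and put $\ell=\lceil D\lambda^{-1/2}\rceil$. Take the side of $\Lambda$ to be $\ell$ times a power of $L$, where $L$ is a large even absolute constant. Divide $\Lambda$ into cells $Q_i$ of side $\ell$, labelled by *sites* $i$, and write $sQ_i$ for the concentric cube of side $s\ell$.

A loop is *long* if its duration exceeds $\ell^2$, and *short* otherwise. Let $Y_i$ be the time spent in $Q_i$ by long loops, and $Y_i'$ the time spent there by long loops with $\sigma\ne f$. A site is *calm* if the pair energy $V_i$ of the particles in $11Q_i$ is at most $C_*\ell^3$.

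Mark each integer-time point of each loop independently with probability $\ell^{-2}$. A *gate* at $i$ is an arc of duration $\ell^2$ that stays in $\frac12Q_i$ and has both ends in $\frac14Q_i$. Let $i$ be an even site and $j$ an adjacent odd one. A *link* on the edge $ij$ is an arc between consecutive marks that stays in $Q_i\cup Q_j$, lasts between $3\ell^2$ and $4\ell^2$, begins with a gate at $i$ and ends with a gate at $j$. Links are disjoint, so by (6) an edge at a calm site carries at most $C\ell$ of them.

Call an event at a site *rare* if, for every set $S$, it occurs at all sites of $S$ with probability at most $\alpha^{|S|}$, where $\alpha\to0$ as $\lambda\to0$. It suffices to check this for well separated sets, and finite unions of rare events are rare.

**(II)** *One has $\mathbb EY_i^2\le C\ell^6$. For suitable $C_*$ and $\delta_0>0$, and for every $\delta>0$ with a suitable $\varepsilon>0$, the following events are rare:*

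- *(a) $i$ is not calm;*
- *(b) $Y_i<\delta_0\ell^3$;*
- *(c) $i$ is calm and $Y_i\ge\delta\ell^3$, but some edge at $i$ has fewer than $\varepsilon\ell$ links;*
- *(c′) the same as (c), with $Y_i'$ and links of colour $\sigma\ne f$.*

The third statement is combinatorial. A *network* is a directed multigraph whose vertices, the *nodes*, are some of the sites, and whose edges we call *lines*. Each node has equally many incoming and outgoing lines. The outgoing lines of an even node, and the incoming lines of an odd node, form six *bundles*, one for each lattice direction. Each bundle has between $K$ and $\Theta K$ lines, and adjacent nodes share the bundle between them.

A *wiring* pairs incoming with outgoing lines at every node. Given the network, choose the wiring with probability proportional to $q^{\#\rm loops}$ and colour the loops independently and uniformly. Let $F_\sigma(i)$ be the fraction of colour $\sigma$ at node $i$.

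**(III)** *Given $q,\Theta$ and $\eta>0$, the following holds for large $K$ and small $\alpha$, uniformly in the volume. Suppose that in a random network every set $S$ is free of nodes with probability at most $\alpha^{|S|}$. Then any two sites $i,j$ are, with probability at least $1-\eta$, nodes with $\max_\sigma|F_\sigma(i)-F_\sigma(j)|\le\eta$.*

We now find such a network in the gas. Fix a large integer $K_1$. On each edge with at least $K_1$ links select $K_1$ of them uniformly at random. Call a site *open* if this is possible on all six of its edges. At open sites erase the interiors of the gates of the selected links, and forget all colours.

Any way of rejoining the loose ends by unmarked gates leaves the number of links on every edge unchanged. Gates at different sites do not interact. Given what remains, the pairings of loose ends therefore have the weight
$$
q^{\#\rm loops}\prod_{i\ \rm open}\Big[\kappa_i\prod_{\text{pairs }(x,y)\text{ at }i}w_i(x,y)\Big]. \tag{9}
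$$
Here $w_i(x,y)$ is the $W^{\ell^2}_{xy}$-integral over gates of the Boltzmann factor of the self-energy and of the interaction with what remains. The factor $\kappa_i\le1$ is the mean Boltzmann factor of the mutual interaction of the gates at $i$.

At a calm site, (6) and (7) bound the mean energy of one gate by $C\ell^2$ and the mean mutual energy of two gates by $C\ell$. Hence, for small $\lambda$,
$$
c_1\bar w\le w_i\le\bar w:=p_{\ell^2}(0),\qquad \kappa_i\ge\kappa:=1-\lambda^{1/4} \tag{10}
$$
for all pairings, with $c_1>0$ independent of $K_1$. Call an open site *usable* if (10) holds. This depends only on what remains.

Next we split off the constant parts of these weights, as in [11]. Using independent coins, declare a usable site *clean* with probability $\kappa/\kappa_i$, and each of its gates *free* with probability $c_1\bar w/w_i\ge c_1$. *Keep* a selected link if both its gates are free. A site is a node if it and its neighbours are usable and clean, and each of its edges has at least $K=c_1^2K_1/2$ kept links.

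Condition also on the coins, and on all pairings except those among the gates of kept links at nodes. The bracket in (9) is then constant, so we have exactly a network, with $\Theta=2/c_1^2$. By (II) and the independence of the coins, the hypothesis of (III) holds with $\alpha$ as small as we please when $K_1$ is large and then $\lambda$ is small.

Fix $\delta>0$ and take $\varepsilon$ from (II). If $Y_i'\ge\delta\ell^3$, then outside a rare event a fraction at least $\varepsilon/C$ of the links on an edge at $i$ have $\sigma\neq f$. Apply the law of large numbers to the selection and the coins. It gives an $\eta>0$, proportional to $\varepsilon c_1^2$ and independent of $K_1$, such that
$$
\mathbb P\big(Y_i'\ge\delta\ell^3,\ i\text{ is a node},\ F_f(i)\ge1-2\eta\big)\to0 \tag{11}
$$
when $\lambda\to0$ and then $K_1\to\infty$.

Fix a site $o$, and let $G$ be the event that $o$ is a node with $F_f(o)\ge1-\eta$. Given the other wirings, the $d$ lines leaving $o$ begin $d$ excursions that return to $o$. These can be coloured with counts $(d_\sigma)$ in $d!/\prod d_\sigma!$ ways, and then wired in $\prod d_\sigma!$ ways. All counts are thus equally likely, as they are in the ideal condensate [2]. It follows that $\mathbb P(G)\ge\frac12(\eta/2)^{q-1}$.

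By (11) and (III), $\mathbb P(G,\ Y_i'\ge\delta\ell^3)\to0$ uniformly in $i$. Since $\mathbb EY_i^2\le C\ell^6$, we can fix $K_1$ so that for all small $\lambda$
$$
\mathbb E\Big[\sum_iY_i'\,\Big|\,G\Big]\le2\delta|\Lambda| .
$$
For small $\lambda$, three more bounds hold with probability tending to one as $|\Lambda|\to\infty$. First, $N\ge(\rho-\delta)|\Lambda|$, by the exponential Chebyshev inequality. Second, short loops contain at most $(\rho_c+\delta)|\Lambda|$ particles, by (5). Third, their moment is at least $-\delta|\Lambda|$, because its variance is at most $f^2\ell^2\mathbb EN$.

Consequently $M\ge(f\rho_s-C\delta)|\Lambda|$ with probability at least $\mathbb P(G)/4$. The field multiplies the partition function by $\mathbb Ee^{hM}$, so
$$
\Pi_\lambda(\mu_\lambda,h)-\Pi_\lambda(\mu_\lambda,0)\ge(f\rho_s-C\delta)\,h\qquad\text{for all }h>0. \tag{12}
$$
Since $\delta$ is arbitrary and $\rho_s/\rho=1-t^{3/2}$, this proves (4).

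We close with some remarks. For $f=1$, Eq. (4) is the law of Ref. [2], now obtained with the field removed at fixed nonzero coupling. No exchange force appears in (1), so the order is still due to statistics. The admissible coupling depends on $t$ and has not been made explicit. We have not treated hard cores, spin-dependent forces or $t=1$, and we do not prove macroscopic occupation of a one-particle state.

## Appendix

**1.** We begin with (I). Put $e(s)=e_c+\nu_cs+\frac12v_0s^2$. Take the ideal Gibbs state at $\mu=-\lambda^2$ and shift the field of one spin component by $\sqrt s$. Wick's theorem and the variational principle give
$$
\Pi_\lambda(\lambda\nu,0)\ge\Pi_0(0,0)+\lambda[\nu(\rho_c+s)-e(s)]-o(\lambda).
$$
The maximum over $s\ge0$ is the right side of (8).

Conversely, let $\rho'|\Lambda|=\mathbb EN$ and $e|\Lambda|=\mathbb EV$ in the interacting state. Its relative entropy with respect to the ideal loop gas at $\mu=-\lambda^2$ is nonnegative, so
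$$
\Pi_\lambda(\lambda\nu,0)\le\Pi_0(0,0)+\lambda(\nu\rho'-e)+\lambda^2\rho'.
$$
Together with (6), the two inequalities show that $\rho',e\le C$ and that the relative entropy is at most $C\lambda|\Lambda|$. It remains to find $s\ge0$ with $\rho'\le\rho_c+s+o(1)$ and $e\ge e(s)-o(1)$.

Fix a large integer $J$, and root each loop at a uniform integer time. Cut each loop longer than $J^2$ into *blocks* of duration $J$. Discard the leftover piece and the *fast* blocks, those with displacement above $J^{2/3}$. Let $s|\Lambda|$ be the mean total duration of the retained blocks.

A free Brownian block is fast with probability $\pi_J\le Ce^{-cJ^{1/3}}$. Any half of an ideal loop has density at most $2^{3/2}$ relative to Brownian motion. Hölder's inequality over three groups of blocks therefore gives, for one ideal loop,
$$
\mathbb E\exp(\#\text{fast}-C\pi_J\,\#\text{blocks})\le C .
$$
The ideal gas has at most $CJ^{-3}$ such loops per unit volume. By the entropy inequality the interacting gas has at most $C(\lambda+J^{-3}+\pi_J)$ fast blocks per unit volume. With (5) for the uncut loops, this yields $\rho'\le\rho_c+s+o(1)$ as $\lambda\to0$ and then $J\to\infty$.

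Tile $\Lambda$ by cubes $U$ of side $R\gg J^2$. Assign to $U$ the uncut loops rooted in it and the $n_U$ retained blocks starting in it. Let $V_U$ be the pair energy of these pieces, so that $V\ge\sum V_U$.

Given the ends of the blocks and everything else, the pieces are independent Poisson loops and bridges (expectation $\mathbb E_0$), reweighted by $e^{-\lambda V'}$. Here $V'\ge0$ is their energy, including the interaction with the rest. The normalizing factor is at most one. On $\{n_U\le n\}$, the moment $\mathbb E_0V_U^2$ is bounded and $\mathbb E_0V'$ has bounded mean. Hence, as $\lambda\to0$,
$$
\mathbb EV_U\ge\mathbb E\big[1_{n_U\le n}\,\mathbb E_0V_U\big]-o(1),
$$
$$
\mathbb E_0V_U=\mathbb E_0(\text{self-energies})+\tfrac12\|\mathbb E_0X\|^2-\tfrac12\sum_{\text{blocks }b}\|\mathbb E_0X_b\|^2 .
$$
The self-energy of the uncut loops per unit volume tends to
$$
\frac q2\sum_{k\le J^2}\sum_{0<d<k}\int v\,p_d\,p_{k-d}=\frac q2\int v\gamma^2-o(1).
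$$
A retained block has self-energy at least $J(v_1-o(1))$, since its increments over any fixed time become Brownian as $J\to\infty$. The last sum is $O(\sqrt J)$ per block, by (7). By (6), as $R\to\infty$,
$$
\|\mathbb E_0X\|^2\ge(1-o(1))\,v_0(\rho_c|U|+Jn_U)^2/|U| .
$$
Also $\mathbb En_U^2$ is bounded uniformly in $\lambda$, by (6) at a fixed time, so the cutoff $n$ can be removed. Jensen's inequality now gives $e\ge e(s)-o(1)$. The limits are taken in the order $\lambda\to0$, $n\to\infty$, $R\to\infty$, $J\to\infty$. This proves (I).

**2.** We turn to (II), taking the sites of $S$ at least 30 apart.

For (a), let $\Gamma$ be the Gibbs state when the pair potential is multiplied by any symmetric function of the two positions with values in $[\frac12,1]$. Let $\Gamma_0$ be the ideal state at $\mu=-\lambda^2$. In $\Gamma\otimes\Gamma_0$ rotate the two fields into each other by an angle $\vartheta(x)$ which is $\pi/2$ on $11Q_i$, vanishes outside $13Q_i$, and has $|\nabla\vartheta|\le C/\ell$. Call the marginals $\Gamma'$ and $\Gamma_0'$.

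The rotation conserves the total particle number. It raises the total kinetic energy by the integral of $|\nabla\vartheta|^2$ against the total density, since the cross terms vanish by gauge invariance. The entropy is subadditive, and $\Gamma_0$ minimizes the ideal free energy. So the ideal free energy of $\Gamma'$ exceeds that of $\Gamma$ by at most $C\ell^{-2}\mathcal N$, where $\mathcal N=\langle N(14Q_i)\rangle_\Gamma+\ell^3$.

The pair density of $\Gamma'$ is that of $\Gamma$ times $\cos^2\vartheta(x)\cos^2\vartheta(y)$, plus terms involving $\Gamma_0$ whose pair energy is at most $C\mathcal N$. The chemical potential term changes by at most $C\lambda\mathcal N$. Since $\Gamma$ minimizes the interacting free energy, $\langle V_i\rangle_\Gamma\le C\mathcal N$.

Choose $i$ to maximize $N_*=\langle N(11Q_i)\rangle_\Gamma$. Then (6) gives $N_*^2\le C\ell^3(N_*+\ell^3)$. Thus $\langle V_i\rangle_\Gamma\le C\ell^3$ for every $i$, and (6) also gives $\mathbb EY_i^2\le C\ell^6$. Now lower the coupling in the cubes $11Q_i$, $i\in S$, gradually to $\lambda/2$, and integrate the derivative of the logarithm of the partition function:
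$$
\mathbb E\exp\Big(\frac\lambda2\sum_{i\in S}V_i\Big)\le e^{C\lambda\ell^3|S|}.
$$
Since $\lambda\ell^3\to\infty$, (a) is rare for large $C_*$.

For (b), let $\varphi_i$ be the normalized Dirichlet ground state of $\frac12Q_i$, with energy $E=12\pi^2/\ell^2$. Let $Z_i$ be the time integral of $v*\varphi_i^2$ along all short loops. One short loop contributes at most $C/\ell$ to $\sum_SZ_i$. So for small $u>0$, (5) gives
$$
\mathbb E\exp\Big(u\ell\sum_SZ_i\Big)\le\exp\big[(1+Cu)\,u\ell\,v_0(\rho_c+o(1))|S|\big].
$$
Hence $Z_i>v_0\rho_c+\delta_0$ is rare.

Suppose that $Z_i\le v_0\rho_c+\delta_0$ and $Y_i<\delta_0\ell^3$. Insert a loop of duration $k=\lfloor\ell^{5/2}\rfloor$ confined to $\frac12Q_i$. Such loops have $\mathfrak m$-measure at least $k^{-1}e^{k(\mu_\lambda-E)}$. For $d\ge k/2$ the Dirichlet heat kernel is $(1+o(1))e^{-Ed}\varphi_i(x)\varphi_i(y)$, uniformly. The mean interaction of the new loop with the others is therefore at most $k(v_0\rho_c+C\delta_0+o(1))$.

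Two of its points at time separation $d\le\ell^2$ have mean interaction at most $(1+o(1))e^{Ed}\int vp_d$. For $\ell^2<d\le k/2$ the bound is $C\ell^{-3}$. Its mean self-energy is thus at most $k(v_1+o(1))$. For small $\delta_0$, Jensen's inequality bounds the total weight of the insertion below by
$$
k^{-1}e^{k\lambda v_0\rho_s/2}\ge e^{c\sqrt\ell}.
$$
The new configuration contains at most $\ell$ such loops, and the events at the other sites of $S$ are unchanged. Each site of $S$ therefore costs a factor $\ell e^{-c\sqrt\ell}$, and (b) is rare.

For (c), fix an edge at $i$. For $0\le j\le\sqrt\ell$, let $\mathcal E_j$ be the event that (c) holds at the other sites of $S$ and that
$$
V_i\le C_*\ell^3+C_1j\ell^2,\qquad Y_i\ge\delta\ell^3-j\ell^2,\qquad \#\text{links on the edge}\le\varepsilon\ell+6j .
$$
On $\mathcal E_j$ the times at which a long loop is at a point $x\in Q_i$ have measure at least $\delta\ell^3/2$. From such a time follow the loop until it leaves a ball about $x$ of radius uniform in $[\ell,2\ell]$, or until time $\ell^2$ has passed. Remove this arc.

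For Brownian motion, by rotation invariance and scaling, the duration $s$ and the endpoint $y$ of the arc have joint law at most
$$
C\ell^{-3}dy\,\big[\ell^{-2}1_{s\le\ell^2}\,ds+\delta_{\ell^2}(ds)\big].
$$
By the strong Markov property and $v\ge0$, this expression times $e^{\mu_\lambda s}$ bounds the weight of the removed arcs.

Put in their place a freshly marked bridge from $x$ to $y$ of duration $s+10\ell^2$. The duration changes by an integer, so the weight of the rest of the configuration is unaffected. With probability at least $c$ the bridge stays in $10Q_i$ and contains a link on the edge. By (6), (7) and Markov's inequality we may also require its energy to be at most $C_1\ell^2$, for a large $C_1$.

These bridges have weight at least $c\ell^{-3}e^{\mu_\lambda s}$, and the new configuration lies in $\mathcal E_{j+1}$. For given $s$, the starting times from which it could have been produced have measure at most $11\ell^2\cdot2\varepsilon\ell$, because the inserted arc contains a link. Therefore
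$$
\tfrac12\delta\ell^3\,\mathbb P(\mathcal E_j)\le C\varepsilon\ell^3\,\mathbb P(\mathcal E_{j+1}).
$$
For $\varepsilon\le\delta/4C$, iteration gives a factor $2^{-\lfloor\sqrt\ell\rfloor}$ for each site of $S$. The operation preserves the colour of the loop, so it proves (c′) as well.

**3.** The rest of the Appendix proves (III). Pins, the stable polynomial of the next-pin permutation, downward induction on the pins and tests on sparse sets all appear in Ref. [7]. That work compares the loops with a Markov walk. We use instead the inequality (A5) for removing one pin, and then combine pairs of colours. The hierarchy of boxes is of a kind familiar in percolation [12].

Partition the sites into nested boxes of side $L^n$, where $n$ is the *level*, and suppose some sites are declared defective. A box of level 0 is *bad* if its site is defective. A higher box is bad if at least two of its $L^3$ children are bad. Other boxes are *good*.

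The *core* of a good box $B$ consists of the sites $i\in B$ for which all boxes from $i$ up to $B$ are good. A *root* is a good box without a good parent. The cores of the roots partition the non-defective sites.

For a function $g$ on a core, define $g_B$ recursively as the mean of $g_b$ over the good children $b$ of $B$. If $B$ is good of level $n$ and $b$ is a good child, we claim that
$$
(g_b-g_B)^2\le C\,64^{-n}\sum_{i\sim j\text{ in core}(B)}(g_i-g_j)^2. \tag{A1}
$$
To see this, let $B,B'$ be adjacent good boxes, and let $\Sigma$ be the sum of $(g_b-g_{b'})^2$ over adjacent good children in $B\cup B'$. These children form a connected set, so the squared oscillation of $g_b$ is at most $2L^3\Sigma$.

Compare each child of $B$ with its translate in $B'$ along a straight row. At most two of the $L^2$ rows meet a bad child. The Schwarz inequality on the others gives
$$
(g_B-g_{B'})^2\le C\Sigma/L+CL^{-4}L^3\Sigma=C_0\Sigma/L
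$$
with an absolute $C_0$. Each child belongs to at most six pairs. Choosing $L$ with $6C_0/L\le1/64$, we gain a factor $1/64$ per level for adjacent boxes. Joining the children of $B$ by paths then gives (A1).

**4.** Fix a pair $P$ of colours and condition on the set of lines with colour in $P$. On these lines the wiring has weight $2^{\#\rm loops}$, and the loops take the two colours independently.

Give a node with $d$ such incoming lines $d$ *slots*. Write its wiring as a bijection from incoming lines to slots, followed by one from slots to outgoing lines. For a set $A$ of slots, called *pins*, let $\mathbb P_A$ give the bijections the weight $2^{\#\text{loops avoiding }A}$. Let $\pi$ send each pin to the next pin on its loop, and put
$$
\mathcal Q(g)=\sum_{a\in A}(g(\pi a)-g(a))^2,\qquad \mathcal D_A(g)=\mathbb E_A\mathcal Q(g),\qquad \Phi=\mathbb E_A\prod_{a\in A}(x'_a+x_{\pi a}).
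$$

A real polynomial is *stable* if it does not vanish when all variables lie in the open upper half-plane. We use the following facts [13].

- Differentiating, identifying variables, or setting a variable to a real number preserves stability or gives zero.
- If $\Phi$ is stable, then ${\rm Im}(\partial_1\Phi/\Phi)\le0$ when all variables lie in the upper half-plane.
- If $\Phi$ is stable and of degree at most one in each variable, so is its symmetrization over any subset of the variables. Moreover $\partial_1\Phi\,\partial_2\Phi-\Phi\,\partial_1\partial_2\Phi\ge0$ at real points.

When all slots are pins, $\Phi$ is a symmetrization of $\prod_{\rm lines}(x'+x)$, so it is stable. Removing a pin $y$ amounts, up to normalization, to identifying $x_y$ with $x'_y$ and differentiating at zero. This turns $(x_a'+x_y)(x_y'+x_b)$ into $x'_a+x_b$, and $x_y'+x_y$ into 2. Hence $\Phi$ is stable for every $A$.

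It follows that $\mathbb E_A\prod_{b\in\pi A_0}x_b$ is stable for $A_0\subset A$. Along $x_b=1+su_b$ with $u_b\ge0$ it has only real zeros in $s$. Factorizing, we obtain
$$
\mathbb E_A\prod_{b\in\pi A_0}(1+su_b)\le\exp\Big(s\,\mathbb E_A\sum_{b\in\pi A_0}u_b\Big) \tag{A2}
$$
whenever all $1+su_b$ are positive.

Now fix $y\in A$, and write $\mathbb E=\mathbb E_A$ and
$$
I=1_{\pi y=y},\quad p=\mathbb EI,\quad U=g(\pi y)-g(y),\quad W=g(\pi^{-1}y)-g(y).
$$
Let $\mathcal D_A^y(g)=\mathbb E(U^2+W^2)$. Removing $y$ multiplies the weight by $1+I$ and lowers $\mathcal Q$ by $2UW$. Thus
$$
(1+p)(\mathcal D_{A\setminus y}-\mathcal D_A)=2b_2-2\,\mathbb EU\,\mathbb EW,\qquad b_2=\tfrac12{\rm Cov}(I,\mathcal Q)-{\rm Cov}(U,W). \tag{A3}
$$

To bound $b_2$, normalize $g(y)=0$ and set $x_a=x'_a=z/2+g(a)$. Let the subscripts 1 and 2 denote derivatives in $x_y'$ and $x_y$. The sum $\sum_a(g(a)+g(\pi a))$ is not random, and the sum of the squares of its terms is a constant minus $\mathcal Q$. Expanding at large $z$ therefore gives
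$$
\frac{z\Phi_1}\Phi=1-\frac{\mathbb EU}z+\frac{\mathbb EU^2}{z^2}+\cdots,\qquad
\frac{z\Phi_2}\Phi=1-\frac{\mathbb EW}z+\frac{\mathbb EW^2}{z^2}+\cdots,
$$
$$
z^2\,\frac{\Phi_1\Phi_2-\Phi\Phi_{12}}{\Phi^2}=p+\frac{b_2}{z^2}+\cdots. \tag{A4}
$$
By stability, $\Phi_1/\Phi=\sum\alpha_j/(z-z_j)$ and $\Phi_2/\Phi=\sum\beta_j/(z-z_j)$, with real $z_j$ and $\alpha_j,\beta_j\ge0$. Comparing coefficients, $\sum\alpha_jz_j^2=\mathbb EU^2$ and $\sum\beta_jz_j^2=\mathbb EW^2$.

The numerator in (A4) is nonnegative for real $z$, so it is the squared modulus of a polynomial. The fraction equals $(\Phi_1/\Phi)(\Phi_2/\Phi-\Phi_{12}/\Phi_1)$, and $\Phi_{12}/\Phi_1$ also has simple poles with nonnegative residues. Hence the fraction is
$$
\Big|\sum_j\frac{\gamma_j}{z-z_j}\Big|^2,\qquad |\gamma_j|^2\le\alpha_j\beta_j .
$$
We conclude that $|\sum\gamma_j|^2=p$ and
$$
b_2=\Big|\sum\gamma_jz_j\Big|^2+2\,{\rm Re}\Big(\overline{\textstyle\sum\gamma_j}\sum\gamma_jz_j^2\Big)\ge-2\sqrt{p\,\mathbb EU^2\,\mathbb EW^2}.
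$$
If $p<1$, any $g$ on $A\setminus y$ can be extended to $y$ so that $\mathbb EU+\mathbb EW=0$. For this extension (A3) gives
$$
\mathcal D_{A\setminus y}(g)\ge\mathcal D_A(g)-2\sqrt p\;\mathcal D_A^y(g). \tag{A5}
$$

**5.** Declare a site $P$-defective unless it is a node with at least $K/4q$ lines of colours $P$ in every bundle. In this part, boxes, cores and roots refer to these defects. Put $\theta=K^{-1/4}$. For large $K$ we prove two statements.

(α) *Let the pin $y$ belong to a site in the core of a root, and let another site of that core have all its slots in $A$. Then $p\le\theta^2/4$.*

(β) *Let $\mathcal T$ be a nonempty set of non-defective sites, with at most $2\cdot8^n$ in the core of any good box of level $n$. Let $A$ contain their slots, and let $g:A\to[0,1]$ take a constant value $g_i$ on the slots of each $i\in\mathcal T$. Then there are constants $\bar g$, one for each root, such that*
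$$
\sum_{i\in\mathcal T}(g_i-\bar g_{{\rm root}(i)})^2\le\frac CK\big(\mathcal D_A(g)+|\mathcal T|\big). \tag{A6}
$$

We derive (β) for $A$ from (α) for strictly larger sets, and (α) for $A$ from (β) for a set containing $A$. Downward induction on $|A|$ then proves both.

For (β), let $A\subset A_1\subset A_2$, where the added slots lie in cores of roots that meet $\mathcal T$, and let $g:A_1\to[0,1]$. For $A_1\subset A'\subset A_2$ let $\Psi(A')$ be the minimum of $\mathcal D_{A'}$ over extensions of $g$. It is attained at some $g_*$ with values in $[0,1]$.

Any other extension $g_*+g'$ has energy $\Psi(A')+\mathcal D_{A'}(g')$, and its local energy at $y$ is at most $2\mathcal D^y_{A'}(g_*)+2\mathcal D_{A'}(g')$. So for $y\in A'\setminus A_1$, (α) and (A5) give
$$
\Psi(A'\setminus y)\ge\Psi(A')-2\theta\,\mathcal D^y_{A'}(g_*).
$$
If $j$ pins remain to be removed, one of them has $\mathcal D^y_{A'}(g_*)\le\min(2\Psi(A')/j,\,2)$. Remove such pins one at a time, using the first bound while $j>|\mathcal T|$ and the second afterwards. This yields
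$$
\Psi(A_2)\le\max\Big(1,\frac{|A_2\setminus A_1|}{|\mathcal T|}\Big)^{8\theta}\big(\mathcal D_{A_1}(g)+|\mathcal T|\big). \tag{A7}
$$

Let $B_n(i)$ be the box of level $n$ containing $i$, or the root of $i$ if that is smaller. Let $A^{(s)}$ consist of $A$ and the slots in the cores of $B_{2^s}(i)$, $i\in\mathcal T$. Extend $g$ successively to $A^{(0)},A^{(1)},\dots$ by (A7).

Step $s$ multiplies $\mathcal D+|\mathcal T|$ by at most $2(6\Theta KL^{3\cdot2^s})^{8\theta}\le4L^{24\theta2^s}$. If $s$ is the least integer with $2^s\ge n\ge1$, then
$$
\mathcal D_{A^{(s)}}(g)\le16n^2L^{96\theta n}\big(\mathcal D_A(g)+|\mathcal T|\big)\le C2^n\big(\mathcal D_A(g)+|\mathcal T|\big).
$$

At a fully pinned node the two bijections are uniform. Two adjacent fully pinned non-defective sites therefore contribute at least $(K/4q)(g_i-g_j)^2$ to $\mathcal D$, where $g_i$ is the mean over the slots. Telescope from $i$ to its root, and use the Schwarz inequality with weights $2^n$, followed by (A1). The left side of (A6) is then at most
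$$
\sum_{n\ge1}2^n\cdot2\cdot8^n\cdot C64^{-n}\cdot\frac{C2^n}K\big(\mathcal D_A(g)+|\mathcal T|\big).
$$
The sum converges, and (β) follows.

For (α), let $y$ lie at the site $i$, which has $d$ slots, $j\ge1$ of them in $A$. Let $A'$ be $A$ together with all slots of $i$. Let $k$ be the number of lines that leave $i$ and reach a pin elsewhere before returning. For $g$ the indicator of the slots of $i$, $\mathcal D_{A'}(g)=2\mathbb E_{A'}k$. Applying (β) to $i$ and the fully pinned site gives $\mathbb E_{A'}k\ge cK$.

Join the $k$ escaping lines to the $k$ arriving ones in a fixed way. Under $\mathbb P_{A'}$ this produces a uniform permutation of the $d$ slots. It is independent of the set of slots that lie in $A$ or emit an escaping line. The size $r$ of that set lies between $\xi/2$ and $\xi$, where $\xi=j+k$.

Passing to $\mathbb P_A$ gives a factor 2 to each cycle avoiding the set. Inserting the other slots one at a time shows that the mean factor is $(d+1)/(r+1)$, and that the induced permutation of the set stays uniform. With $\mathbb E=\mathbb E_{A'}$, we get
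$$
p\le\frac{\mathbb E[1/(r(r+1))]}{\mathbb E[1/(r+1)]}\le8(\mathbb E\xi+1)\,\mathbb E\frac1{(\xi+1)(\xi+2)}\le\frac{8(\mathbb E\xi+1)}{(\mathbb E\xi)^2}.
$$
The last step integrates $\mathbb Eu^\xi\le e^{-(1-u)\mathbb E\xi}$, a consequence of (A2), against $(1-u)\,du$ on $[0,1]$. Thus $p\le C/K\le\theta^2/4$, which is (α).

**6.** Finally we combine the colours. Let $A$ be the slots of a set $\mathcal T$ of nodes. This may be in the two-colour network, or in the full one with $q$ replacing 2 in $\mathbb P_A$. A colouring $\chi$ of $A$ has probability
$$
\mathbb P_A(\chi\circ\pi=\chi)\Big/\sum_{\chi'}\mathbb P_A(\chi'\circ\pi=\chi'),
$$
and the denominator is at least one. The incoming bijections are uniform under $\mathbb P_A$. If the right colour counts arrive at every node, the chance that $\chi$ is reproduced is the reciprocal of the number of colourings with those counts.

Hence, for any event $\mathcal U$ concerning the colours of the lines leaving $\mathcal T$, and any one $\chi$ with given counts,
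$$
\mathbb P(\text{these counts},\ \mathcal U)\le\mathbb P_A(\pi\text{ carries }\chi\text{ to these counts},\ \mathcal U). \tag{A8}
$$
On the right the outgoing lines are coloured by $\chi$. There are at most $(6\Theta K+1)^{q|\mathcal T|}$ choices of counts.

Take a small $\eta'>0$. For each pair $P$, let $r_i$ be the fraction of its first colour among the lines of colours $P$ at $i$. In the core of each $P$-root of level $n$ fix $8^n$ *reference sites*, by choosing eight good children recursively. Now call a site $i$ defective in any of three cases:

1. It is not a node.
2. The colour fractions in one of its bundles differ from $F(i)$ by more than $\eta'$.
3. For some $P$ it is not $P$-defective, and $|r_i-r_j|>\eta'$ for at least half of the reference sites $j$ of its $P$-root.

Let $S$ have at most $2^n$ sites in each box of level $n$. We bound the probability that all its sites are defective in the same way. Case 1 is the hypothesis of (III).

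For case 2, let the sites of $S$ be even. Under $\mathbb P_A$ the bundles are uniform samples of the slots, independently at different nodes. Hoeffding's inequality and (A8) give the bound
$$
\big[12q(6\Theta K+1)^qe^{-2\eta'^2K}\big]^{|S|}.
$$
Odd sites are treated by reversing all lines.

For case 3, fix $P$ and condition on its lines. Give each $i\in S$ an independent uniform reference site $i'$ of its root. Roots of level 0 have no such defects. At level $n\ge1$, a defective $i$ has probability at least $\frac12-4^{-n}\ge\frac14$ of receiving an unused $i'$ with $|r_i-r_{i'}|>\eta'$. At the cost of a factor $4^{|S|}$ we may therefore fix distinct partners $i'$ and require these inequalities.

The set $\mathcal T$ of all $i$ and $i'$ satisfies the hypothesis of (β). By (A6), every such profile $r$ has $\mathcal D_A(r)\ge cK\eta'^2|S|$.

Let $A_0$ be the set of slots to which $\chi$ gives the first colour. By the symmetry among the slots of a node, $\sum_{b\in\pi A_0}r_b$ has $\mathbb P_A$-mean $\sum_{b\in A}r_b^2-\frac12\mathcal D_A(r)$. It equals $\sum_{b\in A}r_b^2$ when the counts are reproduced. Apply (A2) with $s=1$, $u_b=e^{\tau r_b}-1$ and $\tau=\mathcal D_A(r)/(4|A|)$. The right side of (A8) is then at most $\exp[-\mathcal D_A(r)^2/(16|A|)]$. Since $|A|\le12\Theta K|S|$, case 3 has probability at most
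$$
\big[4(6\Theta K+1)^2e^{-c\eta'^4K/\Theta}\big]^{|S|}.
$$

For large $K$ and small $\alpha$ all these bounds are below $\alpha_1^{|S|}$, with $\alpha_1$ as small as we please. Counting parities and pairs separately, there are at most $q^2$ kinds of defect.

A bad box of level $n$ contains $2^n$ defects, found by choosing two bad children recursively. There are at most $L^{6\cdot2^n}$ such sets, and a fraction at least $q^{-2}$ of each is of one kind. The box is thus bad with probability at most $q^2(2L^6\alpha_1^{1/q^2})^{2^n}$. Summing over levels, any two sites lie in the core of the top box with probability at least $1-\eta$.

It remains to show that on the core of any good box $B$ each $F_\sigma$ varies by at most $\eta_1=24q^4\eta'$. Choose $\eta'$ so that $\eta_1\le\eta$ and $L^3(\eta_1+2\eta')\le1/2q$, and use induction on the level.

The cores of adjacent good boxes contain adjacent sites, since at each level at most two of the $L^2$ facing pairs of children include a bad one. Such sites share a bundle, so their values of $F$ differ by at most $2\eta'$. By the induction hypothesis, $F$ varies by at most $1/2q$ on the core of $B$. Some colour $\sigma$ therefore has $F_\sigma\ge1/2q$ on the whole core, and fills at least $K/4q$ lines of each bundle there.

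For every pair $P=\{\sigma,\sigma'\}$, the core of $B$ then lies in the core of a single $P$-root. Case 3 is excluded, so any two of its sites have values of $r$ within $\eta'$ of that at a common reference site. Thus $F_\sigma/(F_\sigma+F_{\sigma'})$ varies by at most $2\eta'$, and $F_{\sigma'}/F_\sigma$ by at most $8q^2\eta'$. Since the fractions sum to one, $F_\sigma$ varies by at most $8q^3\eta'$, and every $F_{\sigma'}$ by at most $\eta_1$. This completes the induction and proves (III).
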